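\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\eps}{\epsilon}
\newcommand{\ot}{\tilde{O}}
\newcommand{\dist}{\mathbf{dist}}
\newcommand{\ball}{\mathbf{ball}}
\newcommand{\rad}{\mathbf{rad}}
\newcommand{\load}{\mathbf{load}}
\newcommand{\poly}{\mathrm{poly}}

\title{Decremental All-Pairs Shortest Paths in Weighted Graphs Against an Adaptive Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $(1+\eps)$-approximate all-pairs shortest paths (APSP) in a weighted undirected graph that undergoes edge deletions. The benchmark for this problem is total time $\ot(mn)$. Roditty and Zwick [FOCS 2004] reached it for unweighted graphs and Bernstein [STOC 2013] for weighted graphs, both assuming an oblivious adversary. Without that assumption, the best bound for weighted graphs is $mn^{1+o(1)}$. In a sparse graph, none of these bounds improves on running Dijkstra's algorithm once per operation.

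We give the first $(1+\eps)$-approximate algorithm that works against an \emph{adaptive} adversary and has \emph{truly sublinear} amortized time per operation in sparse graphs. For every constant $k$, it achieves stretch $1+1/k+\eps$ in time $m^{1-1/(2k+1)+o(1)}$ per deletion and per query. For combinatorial algorithms, a saving of $\Theta(1/k)$ in the exponent is conditionally the best possible, even in a static graph.

We also give a \emph{deterministic} $(1+\eps)$-approximate algorithm with constant query time and total update time $\ot(mn)$. It is self-contained and uses no expanders.
\end{abstract}

\section{Introduction}

A dynamic graph algorithm answers queries about a graph while the graph changes. It is called decremental if the only changes are edge deletions. In decremental APSP the operations are Delete($e$), which removes the edge $e$, and Distance($u,v$), which asks for the current distance $\dist(u,v)$. An algorithm has stretch $\sigma$ if every answer lies between $\dist(u,v)$ and $\sigma\cdot\dist(u,v)$. We measure the total time over the whole sequence of operations.

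An adversary is \emph{oblivious} if it fixes the operations in advance, and \emph{adaptive} if it chooses each operation after seeing the earlier answers. A program that acts on the answers of a data structure is an adaptive adversary, so a guarantee against oblivious adversaries does not cover it.

\paragraph{Related Work:}
In this discussion $\eps$ is constant and weights are polynomially bounded. For a single source, Even and Shiloach~\cite{ES81} achieved total time $O(mn)$ in unweighted graphs. Our starting point is the paper of Bernstein~\cite{Ber17}, which gave the first deterministic improvement for weighted undirected graphs: stretch $1+\eps$ in total time $\ot(n^2)$. Deterministic $m^{1+o(1)}$ bounds have since been proved for undirected graphs~\cite{BPS21} and for directed graphs~\cite{CLMW26}.

For all pairs, total time $\ot(mn)$ with stretch $1+\eps$ is known against an oblivious adversary~\cite{RZ12,Ber13}. Henzinger, Krinninger and Nanongkai~\cite{HKN13} matched it deterministically in unweighted undirected graphs. In weighted graphs, running the algorithm of~\cite{BPS21} from every vertex gives $mn^{1+o(1)}$. Going below $mn$ in sparse graphs has required larger stretch: at least $2+\eps$ against an oblivious adversary~\cite{Che18,DFNV24}, and a large constant or more against an adaptive one~\cite{Chu21,HLS24}.

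In \emph{static} sparse graphs, Agarwal and Godfrey~\cite{AG13} and Agarwal~\cite{Aga14} obtained stretch below $2$ with subquadratic preprocessing and sublinear query time. Their oracles store distances from random landmarks. Such oracles are easy to make decremental against an oblivious adversary, but an adaptive adversary can locate the landmarks and cut them off.

\paragraph{Our Results:}
Throughout, $G$ is an undirected graph with integer weights in $[1,W]$.

\begin{theorem}\label{thm:main}
Let $k\ge1$ be a constant integer and let $0<\eps\le1$. There is a randomized algorithm that processes any sequence of edge deletions and $Q\le\poly(m)$ distance queries, chosen by an \emph{adaptive} adversary, in expected total time
\[
(m+Q)\cdot m^{1-\frac{1}{2k+1}+o(1)}\cdot\eps^{-1}\log(2W).
\]
With high probability, all answers have stretch $1+1/k+\eps$.
\end{theorem}

In particular, for every constant $0<\eps\le1$, we can process $O(m)$ operations with stretch $1+\eps$ in time $m^{2-\eps/5+o(1)}\log(2W)$: take $k=\lfloor1/\eps\rfloor+1$ and accuracy $\eps-1/k$. For stretch $2+\eps$ the exponent is $5/3$.

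The saving in the exponent must shrink with the error, at least for combinatorial algorithms. Dalirrooyfard, Jin, Vassilevska Williams and Wein~\cite{DJVW22} showed the following under the combinatorial $4k$-clique hypothesis. No combinatorial algorithm answers $n$ given queries in a static unweighted graph with stretch below $1+1/k$ in time $O(m^{2-2/(k+1)}n^{1/(k+1)-\gamma})$, for any $\gamma>0$.

Our second result is for constant query time.

\begin{theorem}\label{thm:det}
There is a \emph{deterministic} algorithm that maintains $(1+\eps)$-approximate distances between all pairs of vertices under edge deletions in total update time $mn\cdot\poly(\log(nW),1/\eps)$. The query time is $O(1)$.
\end{theorem}

Both algorithms return distances only, not paths. In Theorem~\ref{thm:main} the query time is polynomial and amortized. Theorem~\ref{thm:det} spends near-linear time per source, but the sources share information, so it does not give a deterministic near-linear algorithm for one source alone.

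\paragraph{Preliminaries:}
The symbols $G=(V,E)$ and $\dist$ refer to the current graph. The original graph has $n$ vertices, $m$ edges and no isolated vertex, and $w(u,v)$ is the weight of edge $(u,v)$. The notation $\ot$ hides polylogarithmic factors. The adversary may have unlimited computational power. It sees all answers, but not the algorithm's random bits, memory or running time. We use one outside result, and only for Theorem~\ref{thm:main}.

\begin{lemma}[\cite{CLMW26}; see also \cite{BPS21}]\label{lem:sssp}
There is a deterministic algorithm that, for a given source $c$, explicitly maintains values $\delta_c(v)$ with $\dist(c,v)\le\delta_c(v)\le(1+\eps)\dist(c,v)$ for all $v$ under edge deletions, in total time $m^{1+o(1)}\eps^{-1}\log(2W)$.
\end{lemma}

\section{High Level Overview}

We first describe Theorem~\ref{thm:main}. Suppose that the graph has constant degree, and call the $b$ vertices nearest to $z$ the ball of $z$. Following~\cite{AG13,Aga14}, a query explores chains of $k$ balls from both endpoints, in time about $b^k$. Either this finds the exact distance, or it meets a ball \emph{all} of whose vertices lie on $(1+1/k)$-approximate shortest paths. It is therefore enough to maintain distances from a set of landmarks that hits every ball.

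A landmark costs us about $m$ time, and an adversary who finds it can remove it with $O(1)$ deletions. So we must keep the landmarks hidden. We place about $t$ of them in each ball, and we access them only through noisy tests that ask whether many landmarks of a given ball certify distance at most $D$. One landmark changes the odds of a test by a factor of only about $1+1/t$. We show that a vertex can take part in about $t^2$ successful tests, and in any polynomial number of failed ones, before much is revealed about it. At that point we resample that vertex alone. Each query has at most one successful test, so it creates about $1/t$ new landmarks on average. The total time is roughly
\[
m\cdot\Big(\frac{tm}{b}+\frac{Q}{t}\Big)+Q\,b^k ,
\]
and we choose $t=\sqrt b$ and $b=m^{2/(2k+1)}$.

Hiding an algorithm's randomness by differential privacy is due to Hassidim et al.~\cite{HKMMS20}, who build on the connection between privacy and generalization~\cite{DFHPRR15}. Beimel et al.~\cite{BKMNSS22} brought the idea to dynamic algorithms. Their generic method runs about $\sqrt Q$ copies of the whole data structure, which for $Q=m$ would cancel our saving. Charging individual elements, and only for successful tests, comes from Kaplan, Mansour and Stemmer~\cite{KMS21}; see also Cohen and Lyu~\cite{CL23}. We combine this accounting with resampling and prove the guarantee that we need directly.

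Theorem~\ref{thm:det} uses a different approach. Each source keeps vertex potentials, which are pushed upward against a penalty for overstretched edges. The only move is to add a small multiple of a smooth function supported on a cluster of low diameter. A move pays for itself by lowering an energy, and deletions never raise the energy. When no move is available, the potential of every vertex is accurate. The clusters are shared by all sources, and we check their diameters with our own estimates at a smaller distance scale.

Optimizing potentials under deletions is the approach of van den Brand et al.~\cite{BCK24}, and Cui et al.~\cite{CLMW26} showed that it can certify all targets at once. Those algorithms move along cuts found by a dynamic expander hierarchy. Our smooth functions instead come from static algorithms for transshipment~\cite{She17,RGHZL22}.

\section{Chains of Balls}

Let $H$ be the graph obtained by replacing each vertex of $G$ with a path of zero-weight edges, with one node for each incident edge. Then $H$ has $N=2m$ nodes and maximum degree $3$. The distance between two nodes of $H$ equals the distance between the corresponding vertices of $G$. We identify a vertex with the first node of its path.

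\begin{definition}
Fix an integer $b\ge2$. For a node $x$, let $\ball(x)$ be the first $b$ nodes settled by Dijkstra's algorithm from $x$ in $H$, with a fixed rule for ties. If fewer than $b$ nodes are reachable, $\ball(x)$ contains all of them. Call $x$ \emph{full} if $|\ball(x)|=b$, and in that case let $\rad(x)$ be the distance from $x$ to the last of these nodes.
\end{definition}

The next lemma is the search of~\cite{AG13,Aga14}, stated without reference to landmarks.

\begin{lemma}\label{lem:chain}
Given $u$ and $v$, a deterministic procedure running in time $O((4b)^k\log N)$ returns a value $\Delta\ge\dist(u,v)$ and a set $Z$ of at most $2(4b)^{k-1}$ full nodes, together with their balls. Either $\Delta=\dist(u,v)$, or some $z\in Z$ satisfies
\[
\dist(u,c)+\dist(c,v)\le(1+1/k)\,\dist(u,v)\qquad\text{for every }c\in\ball(z).
\]
\end{lemma}

\begin{proof}
Let $\ball^+(x)$ consist of $\ball(x)$ and its neighbors, so that $|\ball^+(x)|\le4b$. For $y\in\ball^+(x)$, let $\ell_x(y)$ be the Dijkstra label of $y$ once all edges at $\ball(x)$ have been relaxed. Then $\ell_x(y)\ge\dist(x,y)$, with equality if some shortest $x$--$y$ path lies in $\ball(x)$ except possibly for $y$.

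Put $R_0=\{u\}$ and $\lambda_0(u)=0$. For $0\le i<k$, define
\[
R_{i+1}=\bigcup_{x\in R_i}\ball^+(x),\qquad
\lambda_{i+1}(y)=\min_{x\in R_i:\ y\in\ball^+(x)}\big(\lambda_i(x)+\ell_x(y)\big).
\]
The sets are nested and $|R_i|\le(4b)^i$. Define $R'_i$ and $\lambda'_i$ from $v$ in the same way. Let $\Delta$ be the minimum of $\lambda_k+\lambda'_k$ over $R_k\cap R'_k$, or $\infty$ if this set is empty. Let $Z$ be the full nodes of $R_{k-1}\cup R'_{k-1}$. The bounds on time and size follow, as does $\Delta\ge\dist(u,v)$.

We may assume that $\dist(u,v)$ is finite. Let $P$ be a simple shortest $u$--$v$ path in $H$. Put $x_0=u$, and let $x_{i+1}$ be the first node after $x_i$ on $P$ that is outside $\ball(x_i)$, or $v$ if there is none. By induction, every node of $P$ up to $x_i$ is in $R_i$, and its label $\lambda_i$ is its true distance from $u$. Define $x'_0=v,x'_1,\dots,x'_k$ symmetrically.

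If $x_k$ is not strictly before $x'_k$ on $P$, then both labels of $x_k$ are exact and $\Delta=\dist(u,v)$. Otherwise $x_k\ne v$. So for each $i<k$ the node $x_{i+1}$ is outside $\ball(x_i)$, which means that $x_i$ is full and $\rad(x_i)\le\dist(x_i,x_{i+1})$. The same holds on the side of $v$. These $2k$ subpaths of $P$ are edge-disjoint, so some $z\in Z$ on $P$ has $\rad(z)\le\dist(u,v)/(2k)$. Every $c\in\ball(z)$ then has $\dist(u,c)+\dist(c,v)\le\dist(u,v)+2\,\rad(z)$.
\end{proof}

\section{Landmarks That Stay Hidden}

This section does not involve graphs. Fix a universe of $N$ elements and an integer $L\ge1$. Let $t$ be a multiple of $16$ with $160L^2\le t<b$. Put
\[
\eta=\frac{16L}{t},\qquad
\tau=\Big\lfloor\frac{1}{100\eta^2L}\Big\rfloor=\Big\lfloor\frac{t^2}{25600L^3}\Big\rfloor .
\]
Then $\eta\le1$, $\tau\ge L$ and $\eta^2L\tau\le1/100$.

\begin{definition}\label{def:test}
To \emph{sample} an element, set its counter to $0$ and decide by a fresh coin, with probability $t/b$, whether it is a landmark. Initially every element is sampled. The operation $\textsc{Test}(B,A)$ takes a set $B$ of $b$ elements and a subset $A\subseteq B$. If $A$ contains $j$ landmarks, the test succeeds with probability
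\[
\frac{1}{1+e^{-\eta(j-t/16)}}.
\]
After a success, the counter of every element of $B$ increases by one, and every element whose counter reaches $\tau$ is sampled again.
\end{definition}

\begin{lemma}\label{lem:hidden}
Suppose that a tester makes at most $T$ tests, choosing each one from the outcomes of the earlier ones and from its own randomness.
\begin{enumerate}
\item With probability at least $1-7NT^2e^{-L}$, every test with $A=B$ succeeds and every test with $A=\emptyset$ fails.
\item If the tester stops after at most $Q$ successes, then the expected number of samplings that produce a landmark is at most $tN/b+tQ/\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $N+Qb/\tau$ samplings. Each produces a landmark with probability $t/b$, independently of everything before it. This proves the second part.

For the first part, fix the tester's randomness and pad its sequence to exactly $T$ tests. Draw $T+1$ coins for each element in advance, and let $\xi\in\{0,1\}^{N(T+1)}$ be the vector of all coins. Fix $i\le T$, and let the \emph{transcript} $\omega$ be the outcomes of the first $i-1$ tests. The transcript determines the first $i$ tests and all counters up to that time. Hence it also determines which coin of each element is in use at each of these tests.

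For a coin $a$ with $\xi_a=0$, let $\xi+a$ be the vector with that coin changed to $1$. Call the pair $(\xi,\omega)$ \emph{good} if
\[
\Pr[\omega\mid\xi+a]\ \ge\ \tfrac12\Pr[\omega\mid\xi]\qquad\text{for every $a$ with $\xi_a=0$.}
\]

\begin{claim}\label{claim:good}
The probability that $(\xi,\omega)$ is not good is at most $\kappa:=N(T+1)e^{-L}$.
\end{claim}

\begin{proof}
Fix $\xi$ and a coin $a$ with $\xi_a=0$, and draw $\omega$ conditioned on $\xi$. Call one of the first $i-1$ tests \emph{relevant} if $a$ is the coin in use for an element of its set $A$. For such a test, let $p$ be its success probability under $\xi$, and let $Y\in\{0,1\}$ be its outcome. Let $S$ and $P$ be the sums of $Y$ and of $p$ over the relevant tests. Every relevant success increases the counter of the element that owns $a$, so $S\le\tau$.

Changing $\xi$ to $\xi+a$ multiplies the odds of success of each relevant test by $e^\eta$, and does not affect the other tests. So the probability of the observed outcome of a relevant test is multiplied by
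\[
\frac{e^{\eta Y}}{1+p(e^\eta-1)}\ \ge\ \exp\big(\eta Y-(\eta+\eta^2)p\big).
\]
Taking the product over the tests gives
\begin{equation}\label{eq:ratio}
\ln\frac{\Pr[\omega\mid\xi+a]}{\Pr[\omega\mid\xi]}\ \ge\ -\eta(P-S)-\eta^2P .
\end{equation}

Put $\gamma=\sqrt{L/\tau}\le1$. Whether a test is relevant, and its value $p$, are determined by the earlier outcomes. Given those outcomes, $\mathbb E[e^{-\gamma Y}]\le\exp(-(1-e^{-\gamma})p)$. Therefore $\exp((1-e^{-\gamma})P-\gamma S)$ has expectation at most $1$. By Markov's inequality, with probability at least $1-e^{-L}$ we have $(1-e^{-\gamma})P\le\gamma S+L$. Since $1-e^{-\gamma}\ge\gamma/(1+\gamma)$, this implies
\[
P\le(1+\gamma)(S+L/\gamma)\le S+3\sqrt{L\tau}\le4\tau .
\]
The right side of~\eqref{eq:ratio} is then at least $-3\eta\sqrt{L\tau}-4\eta^2\tau\ge-0.34>-\ln2$. A union bound over $a$ completes the proof of the claim.
\end{proof}

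Let $B$ be the set used in test $i$. Let $\pi_j$ be the probability that $B$ contains exactly $j$ landmarks at that time. Let $\kappa_j$ be the probability that this happens and $(\xi,\omega)$ is not good. By Claim~\ref{claim:good}, $\sum_j\kappa_j\le\kappa$.

Take a good pair $(\xi,\omega)$ in which $B$ has $j<t/4$ landmarks. Of the $b$ coins in use for $B$, which depend only on $\omega$, exactly $b-j$ are zero. For each such coin $a$, the set $B$ has $j+1$ landmarks in the pair $(\xi+a,\omega)$, and
\[
\Pr[\xi+a,\omega]\ \ge\ \frac12\cdot\frac{t}{b-t}\cdot\Pr[\xi,\omega].
\]
A pair with $j+1$ landmarks in $B$ arises in this way at most $j+1$ times. Hence
\[
(j+1)\pi_{j+1}\ \ge\ \frac{(b-j)t}{2(b-t)}(\pi_j-\kappa_j)\ \ge\ \frac t2(\pi_j-\kappa_j).
\]
As $j+1\le t/4$, we get $\pi_j\le\pi_{j+1}/2+\kappa_j$. Unrolling this from $\pi_{t/4}\le1$ and summing gives
\[
\sum_{j<t/8}\pi_j\ \le\ 2^{-t/8}+2\kappa\ \le\ e^{-L}+2\kappa .
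\]

A test with at least $t/8$ landmarks in $A$ fails with probability at most $e^{-\eta t/16}=e^{-L}$. A test with $A=\emptyset$ succeeds with probability at most $e^{-L}$. So test $i$ violates the first part with probability at most $3e^{-L}+2\kappa\le7NTe^{-L}$. A union bound over $i$ proves the lemma.
\end{proof}

\section{The Sublinear Algorithm}

We now prove Theorem~\ref{thm:main}. We may assume that $\eps^{-1}$ and $\log W$ are at most $m$, and that $m$ exceeds a suitable constant. Otherwise, running Dijkstra's algorithm for each query meets the bound.

Let $\eps'=\eps/6$ and $b=\lceil m^{2/(2k+1)}\rceil$. Let $t$ be the least multiple of $16$ that is at least $\sqrt b$, and let $L=\lceil c_0\ln m\rceil$ for a large constant $c_0$. Then $160L^2\le t<b$. We apply Definition~\ref{def:test} to the nodes of $H$.

For every node $c$, landmark or not, let $\delta_c$ denote the estimates that Lemma~\ref{lem:sssp} would hold after the deletions so far, with accuracy $\eps'$ and with the vertex of $c$ as the source. These values depend only on the sequence of deletions. We compute them only for the current landmarks. When a node becomes a landmark, we start its data structure on the original graph and replay the deletions. When a node is sampled again, we discard its data structure.

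\medskip\noindent{\bf Answering a Query:}
Given $u\ne v$, compute $\Delta$ and $Z$ by Lemma~\ref{lem:chain}. Let $D$ run upward through the powers of $1+\eps'$, from $1$ to the first power that is at least $4nW$. For each $D$ and each $z\in Z$, call
\[
\textsc{Test}\big(\ball(z),\ \{c\in\ball(z):\delta_c(u)+\delta_c(v)\le D\}\big).
\]
At the first success, stop and return $\min\{\Delta,D\}$. If every test fails, return $\Delta$. A test needs only the number of landmarks in its second argument, so it takes $O(b)$ time.

\medskip\noindent{\bf Approximation Analysis:}
Both arguments of every test are determined by the operations so far, and every answer is determined by the operations and the test outcomes. So the adversary and the query procedure together form a tester in the sense of Lemma~\ref{lem:hidden}. It makes $T=\poly(m)$ tests. For large enough $c_0$, the first part of that lemma therefore holds with high probability. Assume that it does.

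A successful test has a nonempty second argument, so $\dist(u,v)\le D$. Thus no answer is too small. If $\Delta=\dist(u,v)$, the answer is exact. Otherwise, let $z$ be the node given by Lemma~\ref{lem:chain}. Once $D\ge(1+\eps')(1+1/k)\dist(u,v)$, the second argument of the test at $z$ is all of $\ball(z)$, and the test succeeds. The answer is therefore at most
\[
(1+\eps')^2(1+1/k)\,\dist(u,v)\le(1+1/k+\eps)\,\dist(u,v).
\]

\medskip\noindent{\bf Running Time:}
Each query has at most one success. By Lemma~\ref{lem:hidden}, the expected number of single-source structures ever created is
\[
\frac{tN}{b}+\frac{tQ}{\tau}=\ot\Big(\frac{m+Q}{\sqrt b}\Big)=\ot\big((m+Q)\,m^{-1/(2k+1)}\big).
\]
Each costs $m^{1+o(1)}\eps^{-1}\log(2W)$ in total. The search and the tests of one query take $O((4b)^k\eps^{-1}\log(mW))$ time, and $b^k=O(m^{1-1/(2k+1)})$. Adding these costs gives the stated bound.

Finally, all probabilities can be rounded to $O(\log m)$ bits. There are only $\poly(m)$ random choices, so this changes the distribution of the execution by an inverse polynomial amount. This proves Theorem~\ref{thm:main}.\qed

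\section{Smooth Covers}

We turn to Theorem~\ref{thm:det}. The parameters of the last three sections are no longer needed. Put
\[
q=\lceil\log_2n\rceil+2,\qquad h=q^2,\qquad\rho=2hq,\qquad\alpha=4\rho .
\]

\begin{definition}
A \emph{smooth cover} is a family of clusters $C\subseteq V$. Each cluster has a function $\psi_C:V\to[0,1]$ that vanishes outside $C$, and $\sum_C\psi_C(v)=1$ for every vertex $v$.
\end{definition}

We keep one cover for each scale $\Lambda_j=2^j$. At scale $\Lambda_0$, the clusters are the single vertices with their indicator functions. At each larger scale $\Lambda$, we start with the one cluster $V$, with $\psi_V\equiv1$, and with a mass $\mu(v)=1$ on every vertex. We refine this cover by ball growing, as is usual for static and decremental covers~\cite{AP90,Chu21}.

\medskip\noindent{\bf Splitting a Cluster:}
The input is a cluster $C$ and two vertices $u,v\in C$ with $\dist(u,v)>2\rho\Lambda$. Write $C(z,i)=\{x\in C:\dist(z,x)\le i\Lambda\}$.
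\begin{enumerate}
\item Choose $z\in\{u,v\}$ with $|C(z,\rho)|\le|C|/2$. This is possible because the two sets are disjoint.
\item Find $0\le i<\rho$ such that $I=C(z,i)$ and $O=C(z,i+1)$ satisfy $\mu(O\setminus I)\le\mu(I)/(2h)$.
\item Let $\chi(x)=\min\{1,\max\{0,\,i+1-\dist(z,x)/\Lambda\}\}$. Create a new cluster $O$ with the function $\psi_C\chi$. Replace $C$ by $C\setminus I$, with the function $\psi_C(1-\chi)$.
\item Double the mass of every vertex of $O\setminus I$.
\end{enumerate}
The result is a smooth cover, and neither of the two clusters contains both $u$ and $v$. Memberships and function values change only at vertices of $O$.

\begin{lemma}\label{lem:cover}
Step 2 is always possible. At each scale $\Lambda$, every vertex lies in at most $q$ clusters, and belongs to the set $O$ in at most $h$ splits. Every cluster $C$ and every current edge $(x,y)$ satisfy
\[
|\psi_C(x)-\psi_C(y)|\le2h\cdot w(x,y)/\Lambda .
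\]
\end{lemma}

\begin{proof}
The claims are immediate at scale $\Lambda_0$. For the other scales, we show by induction over the splits that $\mu(V)\le2n$. Suppose that this holds before a split. If Step~2 failed, the mass of $C(z,\rho)$ would exceed $(1+\frac1{2h})^{\rho}\ge2^q>2n$, which is impossible.

Each vertex has been doubled at most $\log_2(2n)\le q-1$ times before this split. It gains a cluster only when it is doubled, so it has at most $q$ copies, one in each of its clusters. A copy that belongs to $I$ moves to a cluster of at most half the size, and clusters never grow. So each copy moves at most $q-2$ times. Counting the present split, a vertex has been in $I$ at most $q(q-2)$ times and in $O\setminus I$ at most $q$ times. The total is at most $h$.

Each split adds at most $\mu(I)/(2h)$ mass, and masses only increase. After the present split we therefore have $\mu(V)\le n+\frac{1}{2h}\cdot h\,\mu(V)$, so $\mu(V)\le2n$. This completes the induction.

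Finally, $|\chi(x)-\chi(y)|\le w(x,y)/\Lambda$ for every edge $(x,y)$. Hence a split increases $\max_C|\psi_C(x)-\psi_C(y)|$ by at most $w(x,y)/\Lambda$. There is no increase unless $x$ or $y$ is in $O$, which happens at most $2h$ times.
\end{proof}

Section~\ref{sec:det} will choose the splits so as to maintain the following.

\begin{invariant}[Diameter]
Any two vertices in a cluster of scale $\Lambda_j$ are at distance at most $\alpha\Lambda_j$ in $G$.
\end{invariant}

\section{One Source and One Threshold}

Assume that $\eps\le1/10$. Fix a source $s$ and a threshold $1\le D\le2nW$. Let $J$ be the largest $j\ge0$ with $\alpha\Lambda_j\le D$, or $0$ if there is none. In both cases $\Lambda_J\le D<2\alpha\Lambda_J$.

\begin{lemma}\label{lem:threshold}
Suppose that the covers of scales $\Lambda_0,\dots,\Lambda_J$ are given, and that they satisfy the Diameter Invariant initially and after each deletion. Then a deterministic algorithm can mark vertices as \emph{far} so that every marked vertex has $\dist(s,v)>D$ and every unmarked vertex has $\dist(s,v)\le(1+5\eps)D$. Its total time is $m\cdot\poly(\log(nW),1/\eps)$.
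\end{lemma}

\begin{proof}
Add a permanent edge of weight $2D$ from $s$ to every other vertex. The distance from $s$ becomes $d(v)=\min\{\dist(s,v),2D\}$. Let $\deg(v)$ be the \emph{initial} degree of $v$ in this graph, and let $M=\sum_v\deg(v)=O(m)$. View each edge as two opposite arcs. Put
\[
\lambda=\frac{10\ln(M/\eps)}{\eps},\qquad
\beta=\frac{\ln(4M)}{\eps D},\qquad
K=(J+1)q^2,\qquad
\theta=\frac{1}{48\alpha K\beta D}.
\]
Note that $e^{\lambda\eps}=(M/\eps)^{10}\ge10\lambda M$.

We keep a potential $y_v$ for every vertex, initially $0$. For an arc $a=(u,v)$ of weight $w_a$, let $x_a=\exp\big(\lambda((y_v-y_u)/w_a-1)\big)$. The energy, and its derivative in a direction $g\in\mathbb R^V$, are
\begin{align*}
\Phi&=\frac1\lambda\sum_ax_a-\frac1D\sum_v\deg(v)(y_v-y_s),\\
S(g)&=\sum_{a=(u,v)}x_a\,\frac{g_v-g_u}{w_a}-\frac1D\sum_v\deg(v)(g_v-g_s).
\end{align*}

\medskip\noindent{\bf The Algorithm:}
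We use two kinds of functions, which we call \emph{bumps}.
\begin{itemize}
\item For $1\le j\le J$, take intersecting clusters $C'$ of scale $\Lambda_{j-1}$ and $C$ of scale $\Lambda_j$. Then $\psi_{C'}\psi_C$ is a bump with domain $C'\cap C$ and scale $\Lambda_j$.
\item For a cluster $C$ of scale $\Lambda_J$, the function $\psi_C$ is a bump with domain $C$ and scale $\Lambda_J$.
\end{itemize}
By Lemma~\ref{lem:cover}, each vertex is in the domain of at most $K$ bumps. Also, a bump $\phi$ of scale $\Lambda_\phi$ changes by at most $6h\,w_a/\Lambda_\phi$ along an arc $a$. For the added arcs, this holds because $\Lambda_\phi\le D$.

Let $\load(\phi)$ be the sum of $1+x_a$ over the arcs with an endpoint in the domain of $\phi$. Initially and after each deletion, we restore the condition
\begin{equation}\label{eq:balance}
|S(\phi)|\le\theta\cdot\load(\phi)/\Lambda_\phi\qquad\text{for every bump }\phi .
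\end{equation}
We do so by making \emph{steps}. A step is allowed on any bump for which $|S(\phi)|$ is at least half of the right side of~\eqref{eq:balance}. It subtracts $\mathrm{sign}(S(\phi))\,\zeta\Lambda_\phi\,\phi$ from $y$, where $\zeta$ is the largest power of two that is at most $\theta/(4\lambda(6h)^2)$. We mark $v$ as far as soon as $y_v-y_s>(1+\eps)D$.

\medskip\noindent{\bf Update Time:}
A step changes the exponent of each $x_a$ by at most $6h\lambda\zeta\le1$, and only on the arcs counted in $\load(\phi)$. Since $e^z\le1+z+z^2$ for $|z|\le1$, the step changes $\Phi$ by at most
\[
\Big(-\frac{\zeta\theta}{2}+\lambda\zeta^2(6h)^2\Big)\load(\phi)\ \le\ -\frac{\zeta\theta}{4}\,\load(\phi).
\]
A deletion removes positive terms from $\Phi$, and a split does not affect $\Phi$. So $\Phi$ never exceeds its initial value, which is at most $M$.

For a lower bound on $\Phi$, take $v\ne s$. Put $z=(y_v-y_s)/D$ and let $a$ be the added arc $(s,v)$. If $z>4$, then $x_a\ge e^{\lambda z/4}\ge(z/4)e^\lambda\ge2\lambda Mz$. So in every case $\deg(v)\,z\le4\deg(v)+x_a/(2\lambda)$. Summing over $v$ gives
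\begin{equation}\label{eq:energy}
M\ \ge\ \Phi\ \ge\ \frac1{2\lambda}\sum_ax_a-4M .
\end{equation}
Hence the loads of all steps add up to at most $20M/(\zeta\theta)$.

We store $S(\phi)$ and $\load(\phi)$ for every bump, with a list of the bumps that need a step. An arc contributes to at most $2K$ bumps, so a step takes $\ot(K\cdot\load(\phi))$ operations and a deletion takes $\ot(K)$. After a split, we recompute the contributions of the vertices of $O$ and of their arcs. By Lemma~\ref{lem:cover}, this takes $\ot(JhKM)$ operations in all.

The values of the bumps, and hence the potentials, are dyadic numbers with $\poly(\log(nW/\eps))$ bits. The factor of two between an allowed step and a required one lets us round the $x_a$, and the terms of the stored sums, to $O(\log(nW/\eps))$ bits. This gives the stated total time.

\medskip\noindent{\bf Approximation Analysis:}
By~\eqref{eq:energy}, every arc has $x_a\le10\lambda M\le e^{\lambda\eps}$. So $|y_u-y_v|\le(1+\eps)w_a$ on every arc $a=(u,v)$, and therefore
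\begin{equation}\label{eq:lower}
|y_v-y_s|\le(1+\eps)\,d(v).
\end{equation}
A marked vertex thus has $\dist(s,v)>D$, and this stays true under deletions.

For the other direction, suppose that~\eqref{eq:balance} holds. We bound $S(g)$ in two ways for the function
\[
g_v=\exp\Big(\beta\big((1-2\eps)d(v)-(y_v-y_s)\big)\Big).
\]
We have $g_s=1$, and $\ln g$ changes by at most $2\beta w_a$ along an arc $a$. Call $a=(u,v)$ \emph{tight} if $y_v-y_u\ge(1-\eps)w_a$. A tight arc has
\[
g_v\le e^{-\beta\eps w_a}g_u\le e^{-w_a/D}g_u,
\]
and it has $w_a\le5D$ by~\eqref{eq:lower}. Every other arc has $x_a\le(\eps/M)^{10}$. Put
\[
X=\sum_v\deg(v)g_v,\qquad Y=\sum_{\text{tight }a=(u,v)}x_ag_u .
\]

First we write $g$ as a combination of bumps. For a cluster $C$, let $g_C=\min_{v\in C}g_v$. Let $g^{(j)}=\sum_Cg_C\psi_C$, summed over the clusters of scale $\Lambda_j$. Then $g^{(0)}=g$. Because the functions of each cover sum to $1$,
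\[
g^{(j-1)}-g^{(j)}=\sum_{C',C}(g_{C'}-g_C)\,\psi_{C'}\psi_C .
\]
If $v\in C'\cap C$, the Diameter Invariant places both $g_{C'}$ and $g_C$ between $(1-2\alpha\beta\Lambda_j)g_v$ and $g_v$. If $v$ lies in a cluster $C$ of the top scale, then $g_C\le g_v\le2\alpha\beta\Lambda_Jg_v$. Telescoping over the scales gives $g=\sum_\phi c_\phi\phi$, where $|c_\phi|\le2\alpha\beta\Lambda_\phi\,g_v$ for every $v$ in the domain of $\phi$. Since $S$ is linear,~\eqref{eq:balance} yields
\begin{equation}\label{eq:small}
|S(g)|\le2\alpha\beta\theta K\sum_{a=(u,v)}(1+x_a)(g_u+g_v)
\le2\alpha\beta\theta K(4X+2Y)\le\frac{X+Y}{6D}.
\end{equation}

Next we bound $S(g)$ term by term. A tight arc has
\[
\frac{g_v-g_u}{w_a}\le-g_u\,\frac{1-e^{-w_a/D}}{w_a}\le-\frac{g_u}{D+w_a}\le-\frac{g_u}{6D}.
\]
Any other arc contributes at most $2\beta x_ag_v\le g_v/(2D)$. The second sum in $S(g)$ contributes $(M-X)/D$. So
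\[
S(g)\le-\frac{Y}{6D}-\frac{X}{2D}+\frac MD .
\]
Together with~\eqref{eq:small}, this gives $X\le3M$. Thus $g_v\le3M$ for every $v$, which means that
\[
(1-2\eps)\,d(v)\le y_v-y_s+\eps D .
\]
If $v$ is unmarked, then $d(v)\le\frac{1+2\eps}{1-2\eps}D\le(1+5\eps)D<2D$. Hence $\dist(s,v)=d(v)\le(1+5\eps)D$.
\end{proof}

\section{The Deterministic Algorithm}\label{sec:det}

We now prove Theorem~\ref{thm:det}. Run Lemma~\ref{lem:threshold} from every source, for every threshold $D\le2nW$ that has the form $(1+\eps)^i$ with $i\ge0$ or the form $2\rho\Lambda_j$ with $j\ge1$. All of these structures share the same covers.

Initially and after each deletion, process the thresholds in increasing order. When all sources have finished threshold $2\rho\Lambda_j$, repair the cover of scale $\Lambda_j$ as follows. For each pair $(u,v)$ such that source $u$ has just marked $v$ at this threshold, split every cluster that contains both. The split is legal because $\dist(u,v)>2\rho\Lambda_j$.

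Every new cluster is a subset of an old one, so a separated pair stays separated. Any two vertices that share a cluster are therefore at distance at most $(1+5\eps)2\rho\Lambda_j\le\alpha\Lambda_j$. This is the Diameter Invariant. The argument is not circular: scale $\Lambda_j$ is used only by thresholds $D\ge\alpha\Lambda_j>2\rho\Lambda_j$, and these are processed later.

There are $O(n\eps^{-1}\log(nW))$ threshold structures, which take $mn\cdot\poly(\log(nW),1/\eps)$ time together. At each scale, we examine each ordered pair at most once, at cost $\ot(1)$. By Lemma~\ref{lem:cover} there are at most $nh$ splits per scale, and each needs two runs of Dijkstra's algorithm. So the covers fit within the same bound.

For $u\ne v$, we store the estimate $(1+5\eps)(1+\eps)^i$, where $i$ is the least index such that source $u$ has not marked $v$ at threshold $(1+\eps)^i$. This is at least $\dist(u,v)$. Also $\dist(u,v)\ge(1+\eps)^{i-1}$, so the stretch is at most $(1+5\eps)(1+\eps)$. If there is no such $i$, then $\dist(u,v)>nW$, so $u$ and $v$ are disconnected and we store $\infty$. A query is one table lookup. Starting with $\eps/10$ in place of $\eps$ proves Theorem~\ref{thm:det}.\qed

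\section{Conclusions}

We showed that $(1+\eps)$-approximate decremental APSP can be solved in truly sublinear amortized time per operation against an adaptive adversary, and deterministically in $\ot(mn)$ total time with constant query time. Two questions remain open here. The first is whether Theorem~\ref{thm:main} can be made deterministic, or made to report paths. Our method seems unsuited to both, since a reported path reveals a landmark. The second is whether a single source can be handled deterministically in $\ot(m)$ total time in all undirected graphs. By Lemma~\ref{lem:threshold}, it would suffice to maintain smooth covers satisfying the Diameter Invariant within that time.

\end{document}
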